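\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cee}{\mathbb{C}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\scrO}{\mathcal{O}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cinf}{\mathcal{C}^\infty}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\title{Deforming singular Calabi-Yau varieties via closed forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedman has shown that a compact analytic space $Y$ of dimension at least $3$, with trivial dualizing sheaf and isolated local complete intersection singularities, has unobstructed deformations, provided that some resolution satisfies the $\partial\bar\partial$-lemma, the singularities are Du Bois, and $H^1(Y;\scrO_Y)=0$. We give a short direct proof, which does not need the last two hypotheses. To extend an infinitesimal deformation, we extend its volume form as a closed $C^\infty$ form on the smooth locus and read off the new structure sheaf from this form. Neither $T^1$ lifting nor duality is used. For arbitrary isolated Gorenstein singularities, the same argument shows that all obstructions are local.
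\end{abstract}

\maketitle

\section{Introduction}

The small deformations of a compact analytic space are parametrized by its Kuranishi space, and they are called \textsl{unobstructed} when this germ is smooth. Smoothness can be tested one infinitesimal step at a time. A \textsl{small extension} is a surjection $A'\to A$ of Artin local $\Cee$-algebras with one-dimensional kernel, and the Kuranishi space is smooth exactly when, for every small extension, every deformation over $A$ lifts to $A'$. By the theorem of Bogomolov, Tian and Todorov, this is so for compact K\"ahler manifolds with trivial canonical bundle. We are concerned with the following singular analogues of such manifolds.

\begin{definition}
As in \cite{Friedman}, we call a connected compact singular analytic space $Y$ a \textsl{singular Calabi-Yau variety} if it is Gorenstein and $\omega_Y\cong\scrO_Y$.
\end{definition}

Since the germ of a singular point can already be obstructed, it is natural to begin with local complete intersection (lci) singularities. Under suitable K\"ahler hypotheses, unobstructedness was proved for ordinary double points by Kawamata \cite{Kawamata}, Ran \cite{Ran} and Tian \cite{Tian92}, for isolated rational lci singularities in dimension $3$ by Namikawa \cite{Namikawa}, and for $1$-Du Bois lci singularities by Friedman and Laza \cite{FLhigher}. Imagi \cite{Imagi} used harmonic analysis to treat a class of varieties with weighted homogeneous rational singularities. Building on this work, Friedman obtained the following result \cite[Theorem 1.6]{Friedman}, which has since been applied to smoothing problems by Tenie \cite{Tenie}.

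\begin{theorem}\label{thmF}
A singular Calabi-Yau variety $Y$ of dimension $n\ge3$ has unobstructed deformations if it satisfies these three conditions:
\begin{enumerate}
\item[\rm(i)] Some resolution of $Y$ satisfies the $\partial\bar\partial$-lemma.
\item[\rm(ii)] Every singular point of $Y$ is an isolated Du Bois lci singularity.
\item[\rm(iii)] $H^1(Y;\scrO_Y)=0$.
\end{enumerate}
\end{theorem}

The proof in \cite{Friedman} is indirect. The $T^1$ lifting theorem reduces the problem to the surjectivity of a map of $\operatorname{Ext}^1$ groups. Duality over Artin rings, in the form worked out by Gross \cite{Gross}, reduces this in turn to lifting classes in $H^{n-2}(Y;\Omega^1_Y)$. These classes are then shown to be topological by comparing truncated de Rham complexes on $Y$ and on a resolution. The comparison uses the reflexivity of $\Omega^1_Y$, a vanishing theorem of Steenbrink, the Du Bois condition, and the degeneration of a logarithmic Hodge-de Rham spectral sequence.

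Of these ingredients we keep only the degeneration, in Deligne's original form. We construct the lifted deformation directly, on the basis of two observations.
\begin{enumerate}
\item Each local lift of a deformation gives a closed $C^\infty$ form of degree $n$, its volume form. If these forms are patched by a partition of unity, the differential of the result is an exact form with compact support in the smooth locus. By Deligne's theorem it has a primitive in the right step of the Hodge filtration, and subtracting this primitive gives a global closed form $\Theta'$.
\item The functions on the lifted deformation can be defined by the equation $df\wedge\Theta'=0$. This equation has enough solutions, at singular and smooth points alike, because $\scrO_Y$ has depth at least $3$.
\end{enumerate}

The outcome is the following, proved in Section~\ref{section3}.

\begin{theorem}\label{mainthm}
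Suppose that $Y$ is a singular Calabi-Yau variety with isolated singularities, that $n=\dim Y\ge3$, and that some resolution of $Y$ satisfies the $\partial\bar\partial$-lemma. Let $A'\to A$ be a small extension and $\cY$ a deformation of $Y$ over $A$. If the germ of $\cY$ at each singular point of $Y$ lifts to $A'$, then $\cY$ lifts to $A'$.
\end{theorem}

A deformation of an lci germ is given by a lift of the regular sequence defining the germ, and every such lift defines a flat deformation. The local hypothesis is therefore automatic in the lci case, and we obtain:

\begin{corollary}\label{maincor}
If $Y$ is as in Theorem~\ref{mainthm} and its singularities are lci, then $Y$ has unobstructed deformations. In particular Theorem~\ref{thmF} holds, and it remains true with both the Du Bois condition and condition {\rm(iii)} omitted. \qed
\end{corollary}

\begin{remark}
(i) The idea that the volume form turns obstructions into exact forms is due to Tian \cite{Tian87} and Todorov \cite{Todorov}. The closest model for our argument is the work of Goto \cite{Goto}, which follows Hitchin \cite{Hitchin}. On a compact manifold, Goto deforms the closed form itself and deduces unobstructedness from the injectivity of a map to de Rham cohomology. The use of depth $3$ to pass between a singularity and its smooth locus goes back to Schlessinger \cite{Schlessinger}, and local deformations with volume forms are glued, in a logarithmic setting, in \cite{CLM}. The relevance of compact supports and of logarithmic degeneration to the present problem is taken from \cite{Imagi} and \cite{Friedman}.

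\smallskip
\noindent (ii) For singularities which are not lci, Theorem~\ref{mainthm} is a counterpart of the generalized $T^1$ lifting theorems of \cite{Gross}, \cite{Imagi} and \cite{Friedman}. It does not assert that the chosen local lifts are induced by a global one: the construction may change them.
\end{remark}

\subsection*{Notation and conventions}
From now on $Y$ is as in Theorem~\ref{mainthm}. It is Cohen-Macaulay with isolated singularities, hence normal. Let $Z$ be its singular locus and $U=Y-Z$, and put $V^*=V\cap U$ for $V\subseteq Y$ open. Fix a nowhere vanishing holomorphic $n$-form $\omega$ on $U$. Forms are $C^\infty$ and complex valued unless we say otherwise. A form \textsl{lies in $F^p$} if it is a sum of forms of types $(r,s)$ with $r\ge p$.

Artin local $\Cee$-algebras have residue field $\Cee$. The maximal ideal is written $\fm$, and a subscript $0$ denotes reduction modulo $\fm$. For a small extension $A'\to A$, we fix a generator $\eps$ of the kernel. Then $\eps\fm=0$, so $\eps^2=0$ and $\eps\eta=\eps\eta_0$ for every $A'$-valued form $\eta$.

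\section{Results from Hodge theory}\label{section2}

\subsection{Logarithmic forms}
We use the following classical theorem.

\begin{theorem}[Deligne]\label{Deligne}
Let $X$ be a compact complex manifold and $E$ a simple normal crossing divisor in $X$. Assume that $X$, the components of $E$, and all their intersections satisfy the $\partial\bar\partial$-lemma. Then the natural map
$$\mathbb{H}^k(X;\Omega_X^{\ge p}(\log E))\to H^k(X-E;\Cee)$$
is injective for all $k$ and $p$. \qed
\end{theorem}

This is the $E_1$ degeneration of \cite[3.2.13]{HodgeII}, which is stated there for algebraic varieties. It holds as above because the $\partial\bar\partial$-lemma gives the Hodge decomposition on each stratum \cite[5.21]{DGMS}. The logarithmic de Rham complex is then a cohomological mixed Hodge complex, and \cite[8.1.9]{HodgeIII} applies.

Fix a resolution $\pi\colon\hY\to Y$ which is the blowup of an ideal $I$ cosupported on $Z$, and for which $E=\pi^{-1}(Z)$ has simple normal crossings. Then $\hY-E=U$, and the components of $E$ are projective. Since the singularities are isolated, the $\partial\bar\partial$-lemma for one resolution implies it for $\hY$ \cite[Remark 5.2]{FL}. So Theorem~\ref{Deligne} applies to $(\hY,E)$.

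\begin{remark}
The same change of resolution is made in \cite{Friedman}. Here is why it is allowed. If $X$ is the given resolution, a sequence of blowups $X'\to X$ with smooth centers lying over $Z$ makes $I\scrO_{X'}$ invertible, so that $X'$ dominates $\hY$. Each center lies in a fiber of a modification of $Y$. It is therefore Moishezon, and satisfies the $\partial\bar\partial$-lemma \cite[5.23]{DGMS}. Blowing up such a center preserves the lemma \cite[Proposition 2.3]{Meng}, and the lemma descends from $X'$ to $\hY$ \cite[5.22]{DGMS}.
\end{remark}

\begin{lemma}\label{strict}
Let $\alpha$ be an $n$-form on $U$ such that $d\alpha$ lies in $F^p$ and has compact support. Then $d\alpha=d\beta$ for some $n$-form $\beta\in F^p$ on $U$.
\end{lemma}

\begin{proof}
On any complex manifold, the complex of forms lying in $F^p$ computes the hypercohomology of $\Omega^{\ge p}$, by the Dolbeault lemma. Thus the extension of $d\alpha$ by zero defines a class in the first term of
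$$\mathbb{H}^{n+1}(\hY;\Omega_{\hY}^{\ge p})\to
\mathbb{H}^{n+1}(\hY;\Omega_{\hY}^{\ge p}(\log E))\to
\mathbb{H}^{n+1}(U;\Omega_U^{\ge p})\to H^{n+1}(U;\Cee).$$
Its image in the fourth term is zero. By Theorem~\ref{Deligne}, its image in the second term is zero, and hence so is its image in the third. This is the assertion.
\end{proof}

\subsection{Gluing closed forms}
Call a finite open cover $\{V_i\}$ of $Y$ \textsl{admissible} if each $V_i$ is Stein and each point of $Z$ lies in only one $V_i$. Every open cover has an admissible refinement: give each $y\in Y$ a small Stein neighborhood disjoint from $Z-\{y\}$, and pass to a finite subcover.

\begin{proposition}\label{glue}
Let $\{V_i\}$ be admissible and let $A'\to A$ be a small extension. Let $\Theta_i$ be closed $A'$-valued $n$-forms on the $V_i^*$ such that $\Theta_i-\Theta_j\in\eps F^p$ on overlaps. Then there are closed $n$-forms $\beta_i\in F^p$ on the $V_i^*$ such that the forms $\Theta_i-\eps\beta_i$ agree on overlaps.
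\end{proposition}

\begin{proof}
Choose a $\Cee$-linear map $\lambda\colon A'\to\Cee$ with $\lambda(\eps)=1$, and put $\alpha_i=\lambda(\Theta_i)$. Then
$$d\alpha_i=0,\qquad \alpha_i-\alpha_j\in F^p,\qquad \Theta_i-\Theta_j=\eps(\alpha_i-\alpha_j).$$
Let $\{\rho_i\}$ be a $C^\infty$ partition of unity on $Y$ subordinate to $\{V_i\}$, and let $\alpha=\sum_j\rho_j\alpha_j$, a form on $U$. On $V_i^*$ we have $\alpha_i-\alpha=\sum_j\rho_j(\alpha_i-\alpha_j)\in F^p$, and therefore $d\alpha=-d(\alpha_i-\alpha)\in F^p$. Near a point of $Z\cap V_i$ we have $\rho_i=1$, so that $d\alpha=d\alpha_i=0$ there. Hence $d\alpha$ has compact support in $U$. Take $\beta$ as in Lemma~\ref{strict} and set $\beta_i=\alpha_i-\alpha+\beta$. These forms are closed, lie in $F^p$, and satisfy $\beta_i-\beta_j=\alpha_i-\alpha_j$.
\end{proof}

\section{Results from deformation theory}\label{section3}

We first record two standard facts. The first is Scheja's extension theorem \cite{Scheja}, \cite[Chapter II, \S3]{BS}: if a coherent sheaf has depth at least $3$ at the points of a finite set, then removing this set does not change its $H^0$ or $H^1$. Here $\scrO_Y$ has depth $n\ge 3$ and $\Omega^n_U=\scrO_U\cdot\omega$. So for $V\subseteq Y$ open,
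\begin{equation}\label{depth}
H^0(V^*;\scrO_U)=H^0(V;\scrO_Y),\qquad\text{and}\qquad H^1(V^*;\Omega^n_U)=0\ \text{ if $V$ is Stein.}
\end{equation}

The second is Taylor's formula. Let $z$ be a holomorphic map from a complex manifold $M$ to an open set $B\subseteq\Cee^N$, and let $f=(f_1,\dots,f_N)$ be $A$-valued $C^\infty$ functions on $M$ with $f\equiv z\bmod\fm$. For a local section $G$ of $\scrO_B\otimes A$, define $G(f)$ by the finite sum $\sum_\nu(\partial^\nu G)(z)(f-z)^\nu/\nu!$. Then $G\mapsto G(f)$ is a homomorphism of sheaves of $A$-algebras $z^{-1}\scrO_B\otimes A\to\Cinf_M\otimes A$, and
\begin{equation}\label{chain}
d\big(G(f)\big)=\sum_k(\partial_kG)(f)\,df_k.
\end{equation}
It is the \emph{only} such homomorphism taking the coordinates to the $f_k$. Indeed, if $\fm^r=0$, any such homomorphism followed by evaluation at $y\in M$ kills the germs vanishing to order $r$ at $z(y)$, and so is determined by its values on polynomials.

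\subsection{The closed form of a deformation}

\begin{definition}
Let $\cV$ be a deformation over $A$ of an open set $V\subseteq Y$, and let $\cV^*$ be its restriction to $V^*$. A \textsl{$C^\infty$ trivialization} of $\cV$ is a homomorphism of sheaves of $A$-algebras $\phi\colon\scrO_{\cV^*}\to\Cinf_{V^*}\otimes A$ which reduces modulo $\fm$ to the inclusion $\scrO_{V^*}\subseteq\Cinf_{V^*}$. A \textsl{volume form} of $\cV$ is a section $\sigma$ of $\Omega^n_{\cV^*/A}$ with $\sigma_0=\omega$.
\end{definition}

Both notions involve only $\cV^*$, which is smooth over $A$. Any lifts $t_1,\dots,t_n\in\scrO_{\cV^*}$ of local coordinates $z_1,\dots,z_n$ on $V^*$ identify $\scrO_{\cV^*}$ locally with $\scrO_{\Cee^n}\otimes A$. By Taylor's formula, the $C^\infty$ trivializations are locally the maps $G(t)\mapsto G(w)$, where the $w_k$ are arbitrary $A$-valued $C^\infty$ functions lifting the $z_k$. By \eqref{chain}, $\phi$ extends uniquely to a homomorphism of differential graded algebras from $\Omega^\bullet_{\cV^*/A}$ to $A$-valued forms. A volume form $\sigma=u(t)\,dt_1\wedge\cdots\wedge dt_n$ thus gives an $A$-valued form on $V^*$,
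\begin{equation}\label{theta}
\Theta=\phi(\sigma)=u(w)\,dw_1\wedge\cdots\wedge dw_n.
\end{equation}
Again by \eqref{chain}, this form satisfies
\begin{equation}\label{closed}
\Theta_0=\omega,\qquad d\Theta=0,\qquad d\phi(g)\wedge\Theta=0\quad\text{for all }g\in\scrO_{\cV^*}.
\end{equation}

\begin{lemma}\label{lift}
Let $(\cV,\phi,\sigma)$ be as above and let $A'\to A$ be a small extension.
\begin{enumerate}
\item[\rm(i)] If $\cV'$ is a lift of $\cV$ to $A'$, then $\phi$ lifts to $\cV'$. If $V$ is Stein, so does $\sigma$.
\item[\rm(ii)] If $(\cV',\phi',\sigma')$ and $(\cV'',\phi'',\sigma'')$ are two lifts of $(\cV,\phi,\sigma)$ to $A'$, then $\phi''(\sigma'')-\phi'(\sigma')\in\eps F^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Locally, we lift $\phi$ by lifting the $t_k$ and the $w_k$. Given one lift, the others are obtained by adding $g\mapsto\eps D(g_0)$, where $D\colon\scrO_{V^*}\to\Cinf_{V^*}$ is any $\Cee$-linear derivation. These derivations form a sheaf of $\Cinf_{V^*}$-modules, so the local lifts can be patched by a partition of unity. The statement about $\sigma$ follows from \eqref{depth} and the exact sequence
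\begin{equation}\label{ses}
0\to\Omega^n_{V^*}\xrightarrow{\ \eps\ }\Omega^n_{\cV'^*/A'}\to\Omega^n_{\cV^*/A}\to0.
\end{equation}

\noindent (ii) The claim is local. Lift the $t_k$ to both $\cV'$ and $\cV''$. By \eqref{theta}, each of the two forms can be written as $v\,dw'_1\wedge\cdots\wedge dw'_n$, where $v$ lifts $u(w)$ and $w'_k$ lifts $w_k$. Replacing $v$ by $v+\eps b$ and each $w'_k$ by $w'_k+\eps a_k$ changes this expression by
$$\eps\Big(b\,dz_1\wedge\cdots\wedge dz_n+u_0\sum_k dz_1\wedge\cdots\wedge dz_{k-1}\wedge da_k\wedge dz_{k+1}\wedge\cdots\wedge dz_n\Big),$$
which lies in $\eps F^{n-1}$.
\end{proof}

\begin{lemma}\label{exist}
Every deformation of $Y$ over an Artin local $\Cee$-algebra has a $C^\infty$ trivialization and a volume form.
\end{lemma}

\begin{proof}
Over $\Cee$, take the inclusion and $\omega$. By induction on the length, it suffices to lift a pair $(\phi,\sigma)$ from $\cY$ to a given lift $\cY'$ over a small extension. By Lemma~\ref{lift}(i), $\phi$ has a lift $\phi'$, and $\sigma$ has lifts $\sigma_i$ over the members of an admissible cover. By \eqref{ses}, $\sigma_i-\sigma_j=\eps\tau_{ij}$ for holomorphic $n$-forms $\tau_{ij}$. Hence $\phi'(\sigma_i)-\phi'(\sigma_j)=\eps\tau_{ij}\in\eps F^n$. Proposition~\ref{glue} with $p=n$ gives closed $(n,0)$-forms $\beta_i$ with $\tau_{ij}=\beta_i-\beta_j$. Such forms are holomorphic, so the $\sigma_i-\eps\beta_i$ patch to a volume form of $\cY'$.
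\end{proof}

\subsection{Construction of the lift}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Choose $(\phi,\sigma)$ for $\cY$ by Lemma~\ref{exist}. The deformation $\cY$ lifts to $A'$ near each singular point by hypothesis, and it is trivial near each smooth point. So there is an admissible cover $\{V_i\}$ such that each $\cY|V_i$ has a lift $\cV'_i$. By Lemma~\ref{lift}, $(\phi,\sigma)$ lifts to a pair $(\phi_i,\sigma_i)$ on $\cV'_i$, and the closed forms $\Theta_i=\phi_i(\sigma_i)$ satisfy $\Theta_i-\Theta_j\in\eps F^{n-1}$. Proposition~\ref{glue} with $p=n-1$ gives an $A'$-valued form $\Theta'$ on $U$ such that
$$\Theta'|V_i^*=\Theta_i-\eps\beta_i,\qquad \beta_i\in F^{n-1},\qquad d\beta_i=0.$$
For $W\subseteq Y$ open, define
$$\scrO'(W)=\big\{(g,f)\in\scrO_{\cY}(W)\times\big(\Cinf(W^*)\otimes A'\big)\ :\ f\equiv\phi(g)\bmod\eps,\quad df\wedge\Theta'=0\big\}.$$
By the Leibniz rule, $\scrO'$ is a sheaf of $A'$-algebras on $Y$. We show in three steps that $(Y,\scrO')$ is a lift of $\cY$.

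\smallskip
\noindent\textsl{Step 1: the projection $\scrO'\to\scrO_{\cY}$ is surjective.} Let $g$ be a germ of $\scrO_{\cY}$ at a point of $V_i$, singular or not. On a small Stein neighborhood $W\subseteq V_i$ of this point, $g$ lifts to a section $g'$ of $\scrO_{\cV'_i}$. We look for $f$ of the form $\phi_i(g')+\eps h$ with $h\in\Cinf(W^*)$. By \eqref{closed},
$$df\wedge\Theta'=\big(d\phi_i(g')+\eps\,dh\big)\wedge(\Theta_i-\eps\beta_i)=\eps\,(dh\wedge\omega-dg_0\wedge\beta_i).$$
Since $g_0$ is holomorphic and $\beta_i\in F^{n-1}$ is closed, $dg_0\wedge\beta_i$ is a closed form of type $(n,1)$ on $W^*$. By \eqref{depth} and Dolbeault's theorem, it equals $\bar\partial(h\omega)=dh\wedge\omega$ for some $h$. With this choice of $h$, we have $(g,f)\in\scrO'(W)$.

\smallskip
\noindent\textsl{Step 2: $\scrO'$ is flat over $A'$, and $\scrO'/\eps\scrO'=\scrO_{\cY}$.} A section over $W$ of the kernel of the projection is a pair $(0,\eps h)$ with $dh\wedge\omega=0$. This equation says that $h$ is holomorphic on $W^*$, or equivalently, by \eqref{depth}, on $W$. So there is an exact sequence
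$$0\to\scrO_Y\xrightarrow{\ h\mapsto(0,\eps h)\ }\scrO'\to\scrO_{\cY}\to0.$$
Since $\eps\cdot(g,f)=(0,\eps g_0)$, Step 1 shows that the image of $\scrO_Y$ is $\eps\scrO'$. Hence $\scrO'/\eps\scrO'=\scrO_{\cY}$, which is flat over $A$. Moreover $(\eps)\otimes_{A'}\scrO'\cong\scrO'/\fm\scrO'=\scrO_Y$, and the sequence shows that this sheaf injects into $\scrO'$. By the local criterion of flatness for the nilpotent ideal $(\eps)$, $\scrO'$ is flat over $A'$.

\smallskip
\noindent\textsl{Step 3: $(Y,\scrO')$ is an analytic space over $A'$.} Working locally, embed $\cY$ as a closed subspace of $B\times\Spec A$, with $B\subseteq\Cee^N$ open, by functions $g_1,\dots,g_N$. Lift these to sections $(g_k,f_k)$ of $\scrO'$, and write $f=(f_1,\dots,f_N)$. For $G\in\scrO_B\otimes A'$, the uniqueness statement in Taylor's formula gives $G(f)\equiv\phi(G|\cY)\bmod\eps$, and \eqref{chain} gives $d(G(f))\wedge\Theta'=0$. So we have a homomorphism of sheaves of $A'$-algebras
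$$\scrO_B\otimes A'\to\scrO',\qquad G\mapsto\big(G|\cY,\ G(f)\big).$$
Modulo $\fm$ it is the surjection $\scrO_B\to\scrO_Y$, so it is surjective because $\fm$ is nilpotent. Let $J$ be its kernel. By flatness, $J/\fm J$ is the ideal sheaf of $Y$ in $B$. Lifts of finitely many local generators of that ideal generate $J$, again because $\fm$ is nilpotent. Thus $(Y,\scrO')$ is locally a closed analytic subspace of $B\times\Spec A'$.

\smallskip
By Steps 2 and 3, $(Y,\scrO')$ is a deformation of $Y$ over $A'$ whose restriction to $A$ is $\cY$.
\end{proof}

\end{document}
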